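\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{booktabs}
\usepackage{float}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\C}{\mathcal C}

\title{No way back:\\ Go with superko is EXPSPACE-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The superko rule of Go forbids a player to recreate an earlier position.
We prove that deciding the winner of an $n\times n$ position under this
rule is EXPSPACE-complete, even when the history of the game is empty.
This answers a question asked by Robson in 1984. To our knowledge, the best
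previous lower bound was the PSPACE-hardness proved by Lichtenstein and Sipser
in 1980, and EXPSPACE-hardness was known only when the input includes a
succinctly described history. Our reduction simulates directed Geography on an
exponentially large graph. Kos store the current vertex, three renewable ko
threats make the arcs one-way, and two independent ladders punish every move
that leaves the simulation. The result holds for positional and situational
superko, with or without suicide, and for every fixed komi.
\end{abstract}

\section{Introduction}
\label{sec:intro}

The complexity of a generalized two-player game depends largely on how long
play can last. A game that ends after polynomially many moves lies in PSPACE.
Without such a bound, a game may be EXPTIME-complete. This is so for
Chess~\cite{FL81}, Checkers~\cite{Rob84a}, Go with the basic ko
rule~\cite{Rob83} and, by a recent theorem of Carboni and Muscillo,
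Hive~\cite{CM26}. A third level appears when positions may not be repeated,
because the whole history then becomes part of the state.
Robson~\cite{Rob84b} showed that adding such a rule makes Chess and Checkers
EXPSPACE-complete.

Those two variants are artificial, but Go really is played with a no-repeat
rule. It is called \emph{superko}, and it appears in the Chinese, American and
New Zealand rules and in the Tromp--Taylor rules of computer Go~\cite{Tro}.
Robson~\cite{Rob84b} asked whether it makes Go EXPSPACE-complete. Neither half
of his EXPTIME-completeness proof survives the change of rule, and the problem
was left between PSPACE and EXPSPACE; see the discussion of Go in~\cite{HD09}.

Two obstacles stand in the way of a reduction. The first is well known. The
natural way to store a bit in Go is a ko, and either player can undo the
other's move in a ko. A no-repeat game on kos is therefore Geography on an
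\emph{undirected} graph. That game is solved by maximum
matching~\cite{FSU93}, which here takes only exponential time. The second
obstacle is that an irreversible exchange of moves makes every earlier position
unreachable. A single harmless forcing move anywhere on the board would erase
the history in which the computation is stored.

\paragraph{Related work.}
Lichtenstein and Sipser~\cite{LS80} proved Go PSPACE-hard by chasing a large
group through a network of pipes. Hardness for PSPACE was later shown for
ladders~\cite{CT00}, for endgames~\cite{Wol02} and for Kill-all Go with
superko~\cite{Zha19}. The closest result to ours is that of Bl\"aser and
Czerner~\cite{BC26}, who prove EXPSPACE-completeness under Chinese rules when
the input contains a succinct description of the game history. For a bare
position, or a position with an explicit game record, we know of no earlier
bound beyond PSPACE-hardness.

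We borrow several ideas. Deciding the game by a large group under repeated
atari is from~\cite{LS80}. Storing variables in kos and reading them with a
forced chase is from~\cite{Rob83}. Our planar formulas are a variant of
Lichtenstein's~\cite{Lic82}, and our three-point cells are the classical Go
pattern ``sending two, returning one''. The division of play into a faithful
simulation and punished deviations follows Carboni and Muscillo~\cite{CM26}.
They also point out that a normal-play source game is convenient, since a
player who runs out of simulated moves is compelled to deviate. This is how
the games below are decided.

\paragraph{Our contribution.}
We prove that Go with superko is EXPSPACE-complete
(Theorem~\ref{thm:main}). Hardness holds when the history is empty, and also
when the input is a legal game record starting from the empty board. In
particular the problem is not in PSPACE, with no complexity assumption.

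The proof removes the two obstacles separately. We obtain one-way arcs from a
ko fight in which both players must use a ko threat, and in which the threats
are later restored. Three threat cells serve all the arcs of the simulated
graph. We then make the referee of the simulation robust by building it twice.
Every faithful move changes the outcome of both ladders, and no other move can
do so.

\section{Preliminaries}
\label{sec:prelim}

\subsection{The target problem: Go with superko}
\label{sec:go}

Go is played on the points of a square grid. A \emph{chain} is a maximal
connected set of stones of one colour. Its \emph{liberties} are the adjacent
empty points, and it is in \emph{atari} if it has exactly one. The players
alternate. A move is a pass or the placement of a stone on an empty point,
after which the opposing chains without liberties are removed. A placement that
then leaves its own chain without liberties is a \emph{suicide}. Depending on
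the rule set, suicide is either illegal or removes that chain.

\emph{Positional superko} forbids a placement that recreates an earlier board
position. \emph{Situational superko} forbids it only if the same player was to
move in that position. Passing is always legal, and two consecutive passes end
the game. A player scores the points occupied by their stones and the empty
regions bordered only by their stones. White also receives a constant $\kappa$,
the \emph{komi}, and the higher score wins. We fix any one of these rule sets;
the proof is the same for all of them.

\begin{definition}
\label{def:go}
An instance of \emph{Superko Go} is an $n\times n$ position, listed point by
point, in which every chain has a liberty, together with the player to move.
No earlier position is forbidden. The question is whether White can force a
win.
\end{definition}

We use two elementary observations. An \emph{eye} of a chain is an empty point
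all of whose neighbours belong to that chain. A chain with two eyes cannot be
captured unless its owner fills one of them. The opponent cannot occupy these
eyes, so they count for the owner. Our strategies never fill their own eyes.

Next, call a placement \emph{fresh} if it is not a suicide and its point has
never carried a stone of that colour. A fresh move creates a new position, so
superko cannot forbid it.

\subsection{The source problem: Succinct Geography}
\label{sec:geo}

\emph{Geography} is played with a token on a directed bipartite graph, whose
two vertex classes are owned by White and Black. The owner of the current
vertex moves the token along an arc to a vertex not visited before. The start
vertex counts as visited, and a player who cannot move loses.

\begin{definition}
In \emph{Succinct Geography}, each vertex class of the graph $H$ is a copy of
$\{0,1\}^n$. A Boolean circuit decides, for a White vertex $v$ and a Black
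vertex $u$, which of three cases holds: there is an arc $v\to u$, an arc
$u\to v$, or no arc. The question is whether White wins from a given White
vertex $v_0$.
\end{definition}

The following is the exponential version of Schaefer's
theorem~\cite{Sch78}. We include the standard argument.

\begin{theorem}
\label{thm:geo}
Succinct Geography is EXPSPACE-hard.
\end{theorem}

\begin{proof}
EXPSPACE equals alternating exponential time~\cite{CKS81}. We may assume that
the alternating machine makes all its choices first and then computes
deterministically. By the Cook--Levin construction, it accepts if and only if
\[
 \exists x_1\,\forall x_2\,\exists x_3\cdots\; C(x_1,\dots,x_M)=1 ,
\]
where $C$ is a circuit of AND and OR gates over literals. Both $M$ and $C$ have
exponential size, and the type and inputs of a gate are computable in
polynomial time. Constants are gates without inputs.

For each $i$ take a vertex $c_i$, White for odd $i$ and Black for even $i$, two
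Black vertices $x_i$ and $\neg x_i$, and a White vertex $e_i$. Add arcs from
$c_i$ to both literals, from both literals to $e_i$, and from $e_i$ to
$c_{i+1}$, where $c_{M+1}$ is the output gate. OR gates are White, AND gates
are Black, and each gate has arcs to its inputs. An input node labelled $\ell$
is White and has one arc, to the literal vertex $\neg\ell$. Subdivide each arc
whose ends have the same owner by a vertex of the other player. The head of
such an arc is always unvisited when the arc can be used, so this does not
affect play.

Starting at $c_1$, the players choose an assignment by visiting its true
literals, and then descend the circuit to an input $\ell$. If $\ell$ is false,
White is stuck. If it is true, White moves to $\neg\ell$ and Black is stuck.
So White wins exactly when the machine accepts. Vertex names have polynomial
length, unused names are isolated vertices, and no two arcs are antiparallel.
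\end{proof}

\subsection{Overview of the proof}
\label{sec:overview}

\paragraph{Faithful simulation.}
The only part of the board that changes during the simulation is a row of small
\emph{cells}. Three of them are threat cells and the others are kos. In
Section~\ref{sec:cells} we choose a set $\X$ of cell states with White to move
and a set $\Y$ with Black to move. Playing inside $\X\cup\Y$ without repetition
is equivalent to Geography on $H$.

\paragraph{Punishing deviations.}
Section~\ref{sec:gadgets} adds two very large White chains, the \emph{dragons}.
Black wins by capturing either, and White wins by saving both. Black can chase
each dragon along its own \emph{ladder}, a sequence of ataris that reads the
cells. Both ladders succeed in the states of $\X$, and both fail in the states
of $\Y$. White can save either dragon with one move, but not both. So Black
must keep making both ladders succeed, and White must keep making both fail.
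Section~\ref{sec:correctness} shows that the first player who cannot do this
inside $\X\cup\Y$ loses.

\paragraph{Terminology.}
A \emph{wall} is a chain that has two eyes in the initial position. The Black
walls that form the background are the \emph{sea}. A \emph{cord} is a thin
chain that is not a wall; cords are the wires of the construction.

\section{The reduction: cells and one-way connectors}
\label{sec:cells}

\subsection{Cells}
\label{sec:cell-types}

A cell is a row of two or three points, called \emph{slots}. Its \emph{black
slots} (\texttt b) come first, and their neighbours outside the row are stones
of White cords. Its \emph{white slots} (\texttt w) follow, and their neighbours
outside the row are stones of Black cords. These cords will all have liberties
elsewhere. Table~\ref{tab:cells} lists the three types of cell and their
\emph{values}; the surrounding stones are drawn in Figure~\ref{fig:cells}.

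\begin{table}[H]
\centering
\begin{tabular}{@{}lcccccc@{}}
\toprule
type & slots & value $0$ & value $1$ & value $2$ & White's moves & Black's moves\\
\midrule
ko     & \texttt{bw}  & \texttt{X.}  & \texttt{.O}  &              & $0\to1$          & $1\to0$\\
R-cell & \texttt{bww} & \texttt{X..} & \texttt{.O.} & \texttt{.OO} & $0\to1,\ 1\to2$  & $2\to0$\\
S-cell & \texttt{bbw} & \texttt{XX.} & \texttt{.X.} & \texttt{..O} & $0\to2$          & $2\to1,\ 1\to0$\\
\bottomrule
\end{tabular}
\caption{Cells and their regular moves. \texttt X is a Black stone, \texttt O a
White stone, and a dot an empty point.}
\label{tab:cells}
\end{table}

The moves in the table are the \emph{regular moves}. Each places one stone. In
an R-cell, White captures a stone, White adds a second stone, and Black
captures both. An S-cell is the same pattern with the colours exchanged.
White's regular moves raise a value and Black's lower it. Only in a ko can the
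opponent undo a regular move by a single regular move.

A \emph{state} assigns a value to every cell, and states are ordered
coordinatewise. The ladders will read two \emph{facts} about each cell:
\[
 \alpha:\ \text{every black slot carries a Black stone};\qquad
 \beta:\ \text{some white slot carries no White stone}.
\]
At value $0$ both facts hold. At value $1$ of an R- or S-cell only $\beta$
holds. At the top value of any cell neither holds. Hence $\alpha$ implies
$\beta$, and
\begin{equation}
\label{eq:order}
 z\le z' \iff \text{every fact that holds in $z'$ holds in $z$.}
\end{equation}

\subsection{Vertex trees and connectors}
\label{sec:trees}

Fix an instance $H$ of Succinct Geography. We use seven \emph{control} cells:
two R-cells with values $r,r'$, one S-cell with value $t$, and four kos with
values $k,c,d,e$. A control is written $(r,r',t;k,c,d,e)$. Put
\[
 \kappa_W=(1,0,1;1,0,1,1),\qquad \kappa_B=(0,1,2;0,0,0,1).
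\]

The remaining $6n$ cells are kos and hold the \emph{data}. They form two
registers $V$ and $U$ of $n$ digits. Each digit consists of three kos labelled
$0,1,\star$. A digit of $U$ reads $\sigma$ if its ko $\sigma$ has value $1$ and
the other two have value $0$. It is \emph{blank}, written $\square$, if all
three have value $0$. For $V$ we use the same convention with the values $0$
and $1$ exchanged.

For a binary string $p$, the words
\[
 p\,\star\cdots\star\quad(1\le|p|\le n)
 \qquad\text{and}\qquad
 p\,\square\star\cdots\star\quad(0\le |p|<n)
\]
of length $n$ are called \emph{full} and \emph{gapped}, respectively. Two such
words are one ko move apart exactly when one is gapped and the other fills its
blank. They therefore form a tree with root $\square\star\cdots\star$. Its
leaves are the \emph{complete} words, those in $\{0,1\}^n$, and every other
full word has exactly two neighbours.

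\paragraph{Vertex trees.}
The \emph{tree} of a White vertex $v$ consists of the states with control
$\kappa_W$, with $V=v$, and with a full or gapped word in $U$. A complete word
$u$ is admitted only if an arc joins $v$ and $u$, and we then call the state
the \emph{leaf} of that arc. Gapped states belong to $\X$ and full states to
$\Y$.

The tree of a Black vertex $u$ is defined in the same way, with control
$\kappa_B$, with $U=u$, and with the word in $V$. Here gapped states belong to
$\Y$ and full states to $\X$. In both cases the owner of the vertex is to move
at the gapped states.

\paragraph{Connectors.}
Each arc between $v$ and $u$ has a \emph{connector}. It is a sequence of states
with data $V=v$, $U=u$ and with the controls of Table~\ref{tab:conn}. Its first
row is the leaf of the arc in the tree of the tail. Its last row is the leaf in
the tree of the head. The other rows are \emph{inner}. This completes the
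definition of $\X$ and $\Y$.

\begin{table}[H]
\centering\small
\begin{tabular}[t]{@{}rc ccc cccc l@{}}
\toprule
\multicolumn{10}{c}{(a) arc from White to Black}\\
row & set & $r$ & $r'$ & $t$ & $k$ & $c$ & $d$ & $e$ & \\
\midrule
0 & $\Y$ & 1&0&1& 1&0&1&1 & $\kappa_W$\\
1 & $\X$ & 1&0&1& 1&0&0&1 & \\
2 & $\Y$ & 1&1&1& 1&0&0&1 & \\
3 & $\X$ & 1&1&1& 0&0&0&1 & \\
4 & $\Y$ & 2&1&1& 0&0&0&1 & \\
5 & $\X$ & 0&1&1& 0&0&0&1 & \\
6 & $\Y$ & 0&1&1& 1&0&0&1 & low\\
7 & $\X$ & 0&1&0& 1&0&0&1 & \\
8 & $\Y$ & 0&1&2& 1&0&0&1 & \\
9 & $\X$ & 0&1&2& 0&0&0&1 & $\kappa_B$\\
\bottomrule
\end{tabular}\qquad
\begin{tabular}[t]{@{}rc ccc cccc l@{}}
\toprule
\multicolumn{10}{c}{(b) arc from Black to White}\\
row & set & $r$ & $r'$ & $t$ & $k$ & $c$ & $d$ & $e$ & \\
\midrule
0 & $\X$ & 0&1&2& 0&0&0&1 & $\kappa_B$\\
1 & $\Y$ & 0&1&2& 0&1&0&1 & \\
2 & $\X$ & 0&1&1& 0&1&0&1 & \\
3 & $\Y$ & 1&1&1& 0&1&0&1 & \\
4 & $\X$ & 1&1&1& 0&0&0&1 & \\
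5 & $\Y$ & 1&2&1& 0&0&0&1 & \\
6 & $\X$ & 1&0&1& 0&0&0&1 & \\
7 & $\Y$ & 1&0&1& 0&1&0&1 & low\\
8 & $\X$ & 1&0&0& 0&1&0&1 & \\
9 & $\Y$ & 1&0&2& 0&1&0&1 & \\
10& $\X$ & 1&0&2& 0&0&0&1 & \\
11& $\Y$ & 1&0&2& 1&0&0&1 & \\
12& $\X$ & 1&0&2& 1&0&0&0 & \\
13& $\Y$ & 1&0&2& 1&0&1&0 & \\
14& $\X$ & 1&0&1& 1&0&1&0 & \\
15& $\Y$ & 1&0&1& 1&0&1&1 & $\kappa_W$\\
\bottomrule
\end{tabular}
\caption{The two connectors. White moves from $\X$ and Black from $\Y$.}
\label{tab:conn}
\end{table}

Connector (a) is a ko fight. In row 3 White cannot retake $k$, since this would
repeat row 2. White makes a threat in the first R-cell, Black answers, and
White retakes. Now Black cannot retake, makes a threat in the S-cell, and
retakes after White's answer. Connector (b) contains the same fight with the
two R-cells exchanged, and it restores the control $\kappa_W$.

Define the \emph{weight} of a state as the sum of its values minus $3n$. The
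data contribute $0$ if no digit is blank, $-1$ if one digit of $U$ is blank,
and $+1$ if one digit of $V$ is blank. Call a state \emph{marked} if
\[
 t\ge1\quad\text{and}\quad
 \bigl[(r'\ge1\text{ and }k=1)\ \text{ or }\ (r\ge1\text{ and }c=1)\bigr].
\]
Every state above a marked state is marked. The following properties can be
read from the definitions and from Table~\ref{tab:conn}.
\begin{enumerate}[label=(T\arabic*),itemsep=1pt]
\item States of $\X$ have weight $4$, except rows 5, 7 of (a) and rows 6, 8 of
 (b), which have weight $3$. The data of a state of $\X$ contribute at most $0$.
\item States of $\Y$ have weight $5$, except the rows labelled \emph{low},
 which have weight $4$.
\item The low rows are marked, and no state of $\X$ is marked.
\item An $\X$-row and a $\Y$-row of one connector differ in exactly one
 coordinate if and only if they are consecutive. No inner row has control
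 $\kappa_W$ or $\kappa_B$.
\end{enumerate}
By (T1)--(T3), the sets $\X$ and $\Y$ are disjoint. Let $\Gamma$ be the
directed graph on $\X\cup\Y$ whose arcs are White's regular moves from $\X$ to
$\Y$ and Black's regular moves from $\Y$ to $\X$. Let $z_0\in\X$ be the root of
the tree of $v_0$.

\begin{lemma}
\label{lem:arcs}
The arcs of $\Gamma$ are the edges of the vertex trees in both directions, the
forward steps of the connectors, and the reverses of those steps that are ko
moves.
\end{lemma}

\begin{proof}
All the listed arcs are regular moves of the correct player. Conversely,
consider an arc that changes the data. Its two ends have the same control. The
data of at most one end are complete, since complete data all have the same
sum. By (T4), both ends lie in trees of the same colour. The register naming
the vertex is complete at both ends, so it is unchanged, and the arc is a tree
edge.

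An arc that changes the control keeps the data. Either one end is an inner row,
or the ends lie in trees of opposite colours. In both cases the data are
complete. Only one connector has these data, so the ends are consecutive rows
of it by (T4). Finally, only ko moves can be undone in one regular move.
\end{proof}

\begin{lemma}
\label{lem:gamma}
The player who wins Geography on $H$ from $v_0$ wins Geography on $\Gamma$ from
$z_0$.
\end{lemma}

\begin{proof}
Let $P$ have a winning strategy in $H$, and let $P'$ be the opponent. Player
$P$ keeps track of a legal play of $H$ that follows this strategy. At the start
of each round the token has just reached the tree of the current vertex, at the
leaf of the arc last used, or is at $z_0$. All other visited states lie in
trees of earlier vertices and in connectors of arcs already used. By
Lemma~\ref{lem:arcs}, there is only one available move at each full state and
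at each inner row along the way.

If $P$ owns the current vertex, $P$ steers through its tree to the leaf of the
prescribed arc. The token then follows the connector to the tree of an
unvisited vertex, and a new round begins.

If $P'$ owns it, $P$ always makes the only available move. Unless $P'$ gets
stuck at a gapped state, $P'$ moves to the leaf of some arc.

Suppose first that this is an incoming arc. It has not been used, so $P$ moves
from the last row of its connector to the row before. The last step of either
connector is a ko move, and the step before it is not. So $P'$ can go no
further back, and the last row is visited. Thus $P'$ is stuck.

Suppose that it is an outgoing arc. The token follows the connector to the tree
of a vertex owned by $P$. If this vertex is unvisited, a new round begins.
Otherwise the token has already crossed this tree, along a path that avoids the
present leaf. Player $P$ steers towards the nearest state of that path. This
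state is gapped, because all tree neighbours of a full state on the path are
also on the path. It is $P'$ who would have to enter it, so $P'$ is stuck.

The play of $H$ cannot last forever and $P$ always has a move in it. Hence $P'$
is eventually stuck in $\Gamma$.
\end{proof}

\subsection{Separation}
\label{sec:separation}

A ladder can check that a fact holds, but not that it fails. By
\eqref{eq:order}, it can therefore test only a downward closed set of states.
We must make sure that two such tests suffice to keep the players inside
$\X\cup\Y$.

Let $\C_2=\X$. Let $\C_1$ consist of $\X$ and of all states outside $\Y$ that
White can reach from $\X$ by one regular move. Put
\[
 F_j=\{z:\ z\le z'\text{ for some }z'\in\C_j\},\qquad j=1,2.
\]
Then $\X\subseteq F_2\subseteq F_1$. Membership in $\C_1$ and $\C_2$ can be
decided in polynomial time.

\begin{lemma}[Separation]
\label{lem:separation}
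\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},itemsep=1pt]
\item No state of $\Y$ lies in $F_1$.
\item If a regular Black move leads from $\Y$ to a state $z\in F_2$, then
 $z\in\X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $y\in\Y$ and $x\in\X$. If $y\le x$, then $y=x$ by (T1) and (T2), which
is impossible. Now suppose that a regular White move takes $x$ to $z\ge y$. We
must show that $z\in\Y$.

The only White move that adds $2$ to the weight requires $t=0$, and then $x$
has weight $3$. So $z$ has weight at most $5$. If $y$ is not low, it follows
that $z=y$.

Let $y$ be low. Then $z$ is marked and $x$ is not, so the move changes the
control. The data of $x$ are therefore at least the complete data of $y$. By
(T1) they are equal, and $x$ is a row of the connector of $y$. It is smaller
than $y$ in exactly one coordinate, and the move raises that coordinate. In
connector (a), rows $1,3,5,7,9$ lead in this way to rows $2,2,6,8,8$. In
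connector (b), rows $2,4,6,8,10$ lead to rows $3,3,7,9,9$, while rows
$0,12,14$ are smaller than the low row in two coordinates. In every case
$z\in\Y$.

(ii) Let the move take $y\in\Y$ to $z\le x\in\X$. A Black move in an R-cell is
possible only in row 4 of (a) and row 5 of (b), and it leads to the next row.
Every other Black move lowers the weight by $1$. If $y$ is not low, then $z$
has weight $4$, so $z=x$ by (T1).

Let $y$ be low. A move in the S-cell leads to the next row. A move in the ko
$k$ of (a), or the ko $c$ of (b), leads to the previous row. After any other
move $z$ is still marked. Then $x$ is marked too, contrary to (T3).
\end{proof}

\section{The reduction: ladders and embedding}
\label{sec:gadgets}

\subsection{Planar tests}
\label{sec:formula}

Number the cells from left to right, and write $\alpha_i,\beta_i$ for the facts
of cell $i$. We express the test $z\in F_j$ as a formula that can be laid out
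along a single curve.

\begin{lemma}
\label{lem:formula}
For $j=1,2$ we can compute in polynomial time a CNF formula $\Phi_j$, a plane
drawing of its variable--clause incidence graph, and a simple curve $\gamma$,
with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},itemsep=1pt]
\item The facts occur as constants, only in the \emph{input clauses}
 $(\neg p_i\lor\alpha_i)$ and $(\neg q_i\lor\beta_i)$, where $p_i,q_i$ are
 variables. With the facts of a state $z$, the formula is satisfiable if and
 only if $z\in F_j$.
\item Each literal occurs in at most two clauses.
\item The curve passes once through each variable and otherwise avoids the
 drawing. At each variable, the positive occurrences leave on one side of the
 curve and the negative occurrences on the other.
\item The curve starts along a horizontal line through
 $p_1,q_1,p_2,q_2,\dots$. The input clauses lie below this line and the rest of
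 the drawing lies above it. The last variable on the curve occurs in no clause.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a circuit with inputs $p_1',q_1',p_2',\dots$ that accepts exactly the fact
vectors of the states in $\C_j$. Draw it above its row of inputs. Replacing
each crossing by the standard planar crossover~\cite{Gol77} gives a planar
circuit of NAND gates. Encode a gate $g=\neg(a\land b)$ by the clauses
$(a\lor g)$, $(b\lor g)$ and $(\neg a\lor\neg b\lor\neg g)$, which can be drawn
without crossings in the triangle $a,b,g$. Add a unit clause for the output.
Below the circuit add the clauses $(p_i\lor\neg p_i')$ and $(q_i\lor\neg q_i')$
and the input clauses. By \eqref{eq:order}, property (1) holds.

Replace each variable with $m\ge2$ occurrences, other than the $p_i$ and $q_i$,
by a small cycle of $m$ copies joined by implications. Each copy takes one of
the original occurrences. Every variable now has at most three occurrences, at
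most two of each sign. In particular, its occurrences of one sign are
consecutive around it.

Use a polygonal drawing with polynomially many segments, in which each variable
above the input line is the only vertex or bend at its height. After the input
line, let $\gamma$ sweep the horizontal lines through these variables from
bottom to top, in alternating directions. In a small disc around each variable,
reroute $\gamma$ so that it separates the two signs there. Altogether $\gamma$
crosses edges polynomially many times.

Suppose that $\gamma$ crosses the edge joining a literal $\ell$ to a clause.
Put a new variable $a$ at the crossing, replace $\ell$ by $a$ in the clause,
and put a new clause $(\ell\lor\neg a)$ on the edge just before the crossing.
This preserves satisfiability, and the two occurrences of $a$ lie on opposite
sides of $\gamma$. Remove all crossings in this way, treating each edge from
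its variable towards its clause. Finally, end $\gamma$ at a new unused
variable.
\end{proof}

\subsection{Dragons, keys and ladders}
\label{sec:ladders}

We first describe the position by its chains and empty points. The construction
has two \emph{sides}. Side $1$ lies above the row of cells and follows the
drawing of $\Phi_1$. Side $2$ lies below it and follows the mirrored drawing of
$\Phi_2$. A \emph{spare liberty} of a Black cord is an empty point adjacent to
that cord and otherwise only to White walls.

\paragraph{The cords at a cell.}
Each cell has two White cords $M_1,M_2$, both adjacent to each of its black
slots. It has two Black cords $N_1,N_2$, both adjacent to each of its white
slots. The cords $M_j$ and $N_j$ belong to side $j$ and touch each other.

\paragraph{Dragons and keys.}
Side $j$ has a White cord $D_j$, its \emph{dragon}, which includes a
\emph{tail} of $T$ stones. The number $T$ is chosen below. Side $j$ also has a
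Black cord $K_j$, its \emph{key}. The key has two spare liberties and one
further liberty, the \emph{start point} $s_j$. Each key touches both dragons.

\paragraph{Ladders.}
The ladder of side $j$ is a sequence of White cords $Q_0=D_j,Q_1,\dots,Q_m$,
separated by $m$ \emph{steps}. Step $i$ is a pair of empty points, both
adjacent to $Q_{i-1}$. A \emph{joint} of step $i$ is a point adjacent only to
$Q_{i-1}$, $Q_i$ and the sea. There are three kinds of step.
\begin{description}[itemsep=2pt]
\item[Opening.] Step $1$ consists of a joint and the start point $s_j$. The
 point $s_j$ is adjacent only to $D_j$, $K_j$ and White walls.
\item[Probe.] The probe of a cell consists of a joint and a \emph{probe point}.
 This point is adjacent to $Q_{i-1}$, to the cell's cord $M_j$, to a White wall
 and to the sea. It is the only liberty of $M_j$ outside the cell.
\item[Choice.] The choice step of a variable consists of two \emph{gates}, one
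 for each of its literals. Each gate is adjacent to $Q_{i-1}$, to $Q_i$ and to
 two distinct Black cords.
\end{description}
After the opening, the choice steps follow the order of $\gamma$, with the
probe of cell $i$ inserted just before the step of $p_i$. Step $m$ is thus the
choice step of the unused variable. The last cord $Q_m$ has one additional
liberty, the \emph{end point}.

\paragraph{Clauses.}
Each clause of $\Phi_j$ is a Black cord with one spare liberty, adjacent to the
gates of its literals. The cord of $(\neg q_i\lor\beta_i)$ is the cord $N_j$ of
cell $i$. The cord of $(\neg p_i\lor\alpha_i)$ touches the cord $M_j$ of cell
$i$ along five stones. If a literal occurs in fewer than two clauses, the
remaining places at its gate are taken by \emph{dummy} cords. A dummy meets one
gate and has two spare liberties.

A Black stone on a gate will mean that its literal is true. The \emph{points of
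side $j$} are the points of its steps, its end point, and the spare liberties
of its cords, including those of $K_j$.

\subsection{Geometric embedding}
\label{sec:embedding}

\begin{lemma}
\label{lem:embedding}
We can construct in polynomial time a square board, and for each state $z$ a
position $P(z)$ on it, with the following properties.
\begin{enumerate}[label=\textup{(\arabic*)},itemsep=1pt]
\item The positions $P(z)$ differ only in the slots. Outside the slots, every
 chain is a wall or one of the cords above, and every empty point is an eye of
 a wall or a point of one side. Cords have exactly the liberties described.
\item Apart from stones in slots and the contacts named above, a White cord
 touches a Black cord only next to a gate adjacent to both.
\item Each Black cord at a gate of step $i$ has two stones adjacent to the
 gate, to $Q_{i-1}$ or to $Q_i$.
\item For each dragon, each key has four stones adjacent both to that dragon
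 and to a White wall.
\item Every tail stone is adjacent to the sea.
\item A player whose walls survive wins the final count under the following
 condition: for White, that both tails survive; for Black, that Black stones
 occupy $T/2$ points of one tail.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{A plane graph.}
Take a node for each cell, each contact between cords prescribed above outside
the cells, and each point of a side. Add a node, called a \emph{refuge}, for
the White wall at each probe point. Represent every cord by a tree of maximum
degree three that joins its nodes.

This graph has a plane drawing. Each ladder follows its curve $\gamma$. The two
gates of a variable lie on the two sides of the curve, and the clause cords
leave them outwards, by Lemma~\ref{lem:formula}(2)--(3). Each cell is joined to
three consecutive steps of each ladder: its probe, the step of $p_i$ and the
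step of $q_i$. The dragons lie to the left of the cells, with the two keys
between them and the tails in the outer face. Around a gate, the two White
cords are consecutive. Around a cell, the order is $M_1,N_1,N_2,M_2$.

The graph has maximum degree four. So an orthogonal grid drawing with the same
embedding can be computed in polynomial time~\cite{Tam87}. After scaling, we
may put start points and contacts in the interior of straight segments, and
prolong each tail outwards by $T$ stones.

\emph{Tiles.}
Divide the board into $9\times9$ squares. A grid point $(a,b)$ of the drawing
corresponds to the square $(2a,2b)$, which receives a \emph{tile}. In the
figures, capital letters are stones of cords, lower-case \texttt x and
\texttt o are stones of walls, and \texttt+ is an empty point. Every side of a
tile has one of three forms:
\[
 \texttt{xxxxxxxxx}\ \text{(no cord)},\qquad
 \texttt{xxxxOxxxx}\ \text{(White cord)},\qquad
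 \texttt{xoooXooox}\ \text{(Black cord)}.
\]
Cells, gates, start points and contacts use the tiles of
Figures~\ref{fig:cells} and~\ref{fig:tiles}, rotated or reflected as needed.

\begin{figure}[H]
\centering
\begin{minipage}{0.82\linewidth}
\begin{verbatim}
     (a) ko              (b) R-cell            (c) S-cell
x x x x O x x x x     x x x x O x x x x     x x x x O x x x x
x x x x O x o o o     x x x x O x o o o     x x x x O x o o o
x x x x O O X o o     x x x x O O X o o     x x x x O O X o o
x x x x O X X o o     x x x x O X X X o     x x x O O X X o o
O O O O b w X X X     O O O O b w w X X     O O O b b w X X X
x x x O O X o o o     x x x O O X X o o     x x O O O X o o o
x o o X X X o o o     x o o X X X o o o     x o X X X X o o o
x o o o X o o o o     x o o o X o o o o     x o o o X o o o o
x o o o X o o o x     x o o o X o o o x     x o o o X o o o x
\end{verbatim}
\end{minipage}
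\caption{Cell tiles. The cords leaving to the north, east, south and west are
$M_1$, $N_1$, $N_2$ and $M_2$.}
\label{fig:cells}
\end{figure}

\begin{figure}[H]
\centering
\begin{minipage}{0.82\linewidth}
\begin{verbatim}
    (a) gate           (b) start point         (c) contact
x o o o X o o o x     x x x x x x x x x     x x x x x x x x x
x o o o X o o o o     x x x x o o o o o     x x x x o o o o o
x o o X X o o o o     x x x x o o o o o     x x x O X o o o o
x x x O X o o o o     x x x x o o o o o     x x x O X o o o o
O O O O + X X X X     O O O O + X X X X     O O O O X X X X X
x x x x O O X o o     x x x x o o o o o     x x x O X o o o o
x x x x O x o o o     x x x x o o o o o     x x x O X o o o o
x x x x O x o o o     x x x x o o o o o     x x x x o o o o o
x x x x O x x x x     x x x x x x x x x     x x x x x x x x x
\end{verbatim}
\end{minipage}
\caption{The other special tiles. The contact tile is used between a key and a
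dragon, and between a clause cord and $M_j$.}
\label{fig:tiles}
\end{figure}

The remaining tiles are as follows.
\begin{itemize}[itemsep=1pt]
\item A \emph{White junction} has up to three White arms, running from its
 centre to midpoints of sides, and is otherwise sea. Leaving the centre empty
 gives an end point (one arm), a joint (two arms) or a probe point (three
 arms).
\item A \emph{Black junction} has up to three Black arms. The other points
 within $\ell_\infty$-distance $3$ of the arms are White wall stones, and the
 rest is sea. One arm with an empty centre gives a spare liberty.
\item A refuge has one White arm leading into a central $7\times7$ White block
 with two eyes, and is otherwise sea. The whole chain, up to the probe point,
 is a wall.
\end{itemize}
A square between two tiles continues the cord that joins them in a straight
line, or is sea if there is none. If the cord is Black, we put two eyes in the
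middle line of each of its two White margins. Every square with two odd
coordinates is sea with two eyes, and the drawing is framed by sea.

In each tile, every sea stone is connected to a corner, and hence to a square
with two odd coordinates. Every White wall stone is connected to the margin of
a Black cord or belongs to a refuge. So all these chains have two eyes.
Properties (1)--(5) can now be checked on the tiles.

\emph{The count.}
Let $B_0$ and $W_0$ be the numbers of stones and eyes in the Black and White
walls. Let $L$ be the number of all other points outside the two tails. It does
not depend on $T$. Choose an even $T>2(L+1+|\kappa|)$ of polynomial size. Put
the drawing on a sufficiently large square board, and fill the rest with one
Black wall and one White wall. Moving the border between them one point at a
time, we can arrange that $|B_0-W_0-3T/2|\le1$.

If White's walls and both tails survive, Black's lead before komi is at most
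\[
 (B_0+L)-(W_0+2T)\le -T/2+L+1<-|\kappa|.
\]
If Black's walls survive and Black occupies $T/2$ tail points, it is at least
\[
 (B_0+T/2)-(W_0+3T/2+L)\ge T/2-L-1>|\kappa| .
\]
This proves (6).
\end{proof}

The instance of Superko Go is $P(z_0)$, with White to move.

\section{Deviations, punishment and correctness}
\label{sec:correctness}

A \emph{deviation} is any legal move from a position $P(z)$ that is not
regular. Passes are deviations. A one-stone suicide, where it is legal, leaves
the board unchanged, and our strategies answer it as they answer a pass.
Throughout this section, $P(z)$ is assumed to have been reached from $P(z_0)$
by regular moves. Then every placement prescribed in
Lemmas~\ref{lem:black} and~\ref{lem:white} is fresh, and so is allowed by
superko.

\subsection{Deviations}

\begin{lemma}
\label{lem:deviation}
A regular move in $P(z)$ leads to $P(z')$, where $z'$ is given by
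Table~\ref{tab:cells}. A deviation changes no fact of any cell. It removes no
stone that was on the board, except that a Black stone on a probe point may
capture the adjacent cord $M_j$.
\end{lemma}

\begin{proof}
Every wall and cord has at least two liberties, except possibly the cords
$M_j$, which always have their probe points. So a move in a slot removes no
wall or cord, and regular moves act as in the table. The liberties of stones in
slots are slots, and a White stone on a probe point joins a wall. This settles
all moves outside the slots.

A White stone on a black slot is possible only if $\alpha$ is false, and it
changes neither fact. It captures nothing, since in Table~\ref{tab:cells} every
Black chain in the slots is adjacent to an empty white slot. Symmetrically, a
Black stone on a white slot is possible only if $\beta$ is true. It changes
neither fact and captures nothing.

Four other moves remain. White may play on the outer white slot of an R-cell of
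value $0$, and Black on the outer black slot of an S-cell of value $2$. These
moves capture nothing and change no fact. Black's move on the black slot of an
R-cell of value $1$, and White's on the white slot of an S-cell of value $1$,
are one-stone suicides.
\end{proof}

\subsection{Black's punishment}

\begin{lemma}
\label{lem:black}
Let $z\in F_j$. Suppose that Black is to move in $P(z)$, or in a position
obtained from $P(z)$ by a White deviation not on a point of side $j$. Then
Black can force a win.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:deviation}, the cells have the facts of $z$ and no stone has
been removed. The points of side $j$ are empty, and the other key has at least
two liberties. Fix an assignment satisfying $\Phi_j$.

Black plays through the steps of ladder $j$ in order. In the opening Black
takes $s_j$, in a probe the probe point, and in a choice step the gate of the
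true literal. Before each of these moves, the liberties of the dragon are
exactly the two points of the current step. So the move is an atari. If White
extends on the other point, the dragon absorbs the next cord $Q_i$, and its
liberties are the points of the next step.

White's only other way out of atari would be to capture a Black chain adjacent
to the dragon. We show that each such chain always has at least two liberties.
\begin{itemize}[itemsep=1pt]
\item The sea has its eyes, and Black's stones on probe points join it.
\item The key $K_j$ absorbs the stone on $s_j$ and keeps its two spare
 liberties. The other key is not played on any further.
\item A Black stone on a gate joins two distinct cords, so its chain has at
 least two spare liberties. A dummy also has two.
\item Consider a clause containing a true literal. White never gets the gate of
 that literal. Either this gate is empty, and is a liberty in addition to the
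 spare one, or the previous case applies.
\item Consider an input clause satisfied by $\beta_i$. Its cord $N_j$ has an
 empty white slot in addition to its spare liberty.
\item Consider an input clause satisfied by $\alpha_i$. The only liberty of
 $M_j$ is its probe point, so Black's move there captures $M_j$. The clause
 cord then gains five liberties. Until that moment its gate is empty, because
 the probe precedes the step of $p_i$.
\end{itemize}
So White must extend each time, or Black captures the dragon at once. After
step $m$ its only liberty is the end point, and Black captures it there.

The $T$ points of its tail are now empty and adjacent to the sea. Black plays
on them as long as one is empty, and then always passes. These stones join the
sea and cannot be captured, and Black gets at least $T/2$ of them. The game is
finite by superko, and Black wins by Lemma~\ref{lem:embedding}(6).
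\end{proof}

\subsection{White's punishment}

Black may start a ladder and abandon it, or alternate between the two ladders.
The keys prevent Black from using these moves as ko threats.

\begin{lemma}
\label{lem:white}
White can force a win in each of the following cases.
\begin{enumerate}[label=\textup{(\alph*)},itemsep=1pt]
\item White is to move in $P(z)$, and $z\notin F_2$.
\item Black has just deviated from $P(z)$, and $z\notin F_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
A dragon is \emph{safe} if it is joined to a White wall, and \emph{free} if it
has at least three liberties. Dragon $D_j$ is \emph{running} if all of the
following hold:
\begin{itemize}[itemsep=1pt]
\item $z\notin F_j$, and the cells still have the facts of $z$;
\item for some $i\le m$, each step before step $i$ of ladder $j$ carries one
 Black stone, and one White stone on a joint or gate;
\item no other point of side $j$ has been played.
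\end{itemize}
The liberties of a running dragon are the two points of step $i$. Call a
position \emph{guarded} if Black is to move, each dragon is safe, free or
running, and at least one start point is occupied.

\emph{White's first move reaches a guarded position.}
In case (a), White plays $s_1$. Then $D_1$ is safe and $D_2$ is running. In
case (b), $z$ lies in neither $F_1$ nor $F_2$, and the facts are unchanged by
Lemma~\ref{lem:deviation}. If Black played $s_j$, White plays the joint of the
opening of side $j$, and both dragons are running. Otherwise let $j$ be the
side on which Black played, or $j=1$ if there is none. White plays $s_j$,
making $D_j$ safe, and the other dragon is running.

\emph{Black gives atari.}
Suppose that, in a guarded position, Black puts $D_j$ in atari. Then $D_j$ was
running and Black has taken one point of its current step $i$. The other dragon
is not affected. White restores a guarded position as follows.

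If the remaining point is a start point or a probe point, White plays there and
$D_j$ is safe. If it is a joint or gate and $i<m$, White plays there and $D_j$
is running again.

Let $i=m$. Black's stones on the earlier gates define an assignment to all
variables that occur in $\Phi_j$. Since $z\notin F_j$, some clause is false,
and all the gates of its cord carry White stones. We claim that the only
liberty of this cord is its spare one. This is clear unless it is an input
clause. If the clause contains the false fact $\beta$ of a cell, all white
slots of that cell carry White stones. For either kind of input clause, the
fact $\alpha$ of its cell is false. So $M_j$ has had an empty black slot as a
liberty throughout, and has not been captured. This proves the claim.

White captures the clause cord by playing on its spare liberty. By
Lemma~\ref{lem:embedding}(3), the dragon gains at least two liberties, and it
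still has a gate of step $m$. It is now free.

\emph{Black does not give atari.}
The ladders are finite, so Black eventually makes a move from a guarded
position that puts no dragon in atari. Both dragons then have at least two
liberties. Choose a key whose start point is occupied. It has no liberties
other than its spare ones, of which at most two are empty. It touches only
dragons and White walls, so it cannot gain liberties unless a dragon is
captured.

White fills these liberties in at most two moves. This takes no liberty from
either dragon, so Black's one intervening move cannot capture a dragon. The key
is therefore removed, by capture or by Black's suicide.

By Lemma~\ref{lem:embedding}(4), each dragon now has four liberties adjacent to
a White wall. White joins each dragon that is not yet safe to a wall, one after
the other. Black makes at most two moves before this is done, and so cannot
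prevent it. White then always passes, and wins by
Lemma~\ref{lem:embedding}(6).
\end{proof}

\subsection{Correctness and complexity}

\begin{theorem}[Correctness of the reduction]
\label{thm:correct}
White wins Geography on $H$ from $v_0$ if and only if White can force a win in
Go from $P(z_0)$.
\end{theorem}

Call play \emph{faithful} as long as it follows arcs of $\Gamma$. The sets $\X$
and $\Y$ are disjoint, so during faithful play the board determines the player
to move. Under either form of superko, a move along an arc of $\Gamma$ is thus
legal exactly when its head has not been visited.

\begin{proof}[Completeness]
Suppose that White wins on $H$. By Lemma~\ref{lem:gamma}, White has a winning
strategy on $\Gamma$, and follows it while play is faithful. White always has
the prescribed move and $\Gamma$ is finite. So at some $y\in\Y$, Black makes a
move that is not an arc of $\Gamma$.

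If the move is regular, it leads to a state $z\notin\X$. Then $z\notin F_2$ by
Lemma~\ref{lem:separation}(ii), and White wins by Lemma~\ref{lem:white}(a). If
it is a deviation, then $y\notin F_1$ by Lemma~\ref{lem:separation}(i), and
White wins by Lemma~\ref{lem:white}(b).
\end{proof}

\begin{proof}[Soundness]
Suppose that White does not win on $H$. Then Black wins on $H$, and hence on
$\Gamma$. Black follows a winning strategy on $\Gamma$ until, at some $x\in\X$,
White makes a move that is not an arc of $\Gamma$.

If the move is regular, it leads to a state of $\C_1\subseteq F_1$, and Black
wins by Lemma~\ref{lem:black} with $j=1$. If it is a deviation, it avoids the
points of at least one side $j$. Since $x\in F_1\cap F_2$,
Lemma~\ref{lem:black} applies to that side, and Black wins.
\end{proof}

The upper bound is well known.

\begin{lemma}
\label{lem:upper}
Superko Go is in EXPSPACE, also when the input includes a game record.
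\end{lemma}

\begin{proof}
There are at most $2\cdot3^{n^2}$ pairs consisting of a position and a player
to move. Each placement creates a new pair, and there is at most one pass
between consecutive placements. So every play has length $O(3^{n^2})$. A
depth-first search of the game tree stores only the current play.
\end{proof}

\begin{theorem}
\label{thm:main}
Superko Go is EXPSPACE-complete. This holds for positional and situational
superko, with or without suicide, and for every fixed komi. It also holds when
the input is a legal game record starting from the empty board.
\end{theorem}

\begin{proof}
The position $P(z_0)$ is computable in polynomial time, by
Lemmas~\ref{lem:formula} and~\ref{lem:embedding}. Hardness follows from
Theorems~\ref{thm:geo} and~\ref{thm:correct}, and membership from
Lemma~\ref{lem:upper}.

For the last statement, let White place the White stones of $P(z_0)$ one at a
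time while Black passes. Then let Black place the Black stones while White
passes, ending with a wall stone. Every chain of every intermediate position
has a liberty, so nothing is captured and the record is legal. Its earlier
positions all lack the last wall stone, so none of them has the form $P(z)$. No
point has carried a stone of a colour other than its colour in $P(z_0)$, so the
moves prescribed in Lemmas~\ref{lem:black} and~\ref{lem:white} are still fresh.
Both winning strategies therefore remain legal.
\end{proof}

\begin{corollary}
\label{cor:space}
There is an $\varepsilon>0$ such that no algorithm decides Superko Go on
$n\times n$ boards in space $2^{n^{\varepsilon}}$. In particular, the problem
is not in PSPACE. It is in EXPTIME only if EXPTIME${}={}$EXPSPACE.
\end{corollary}

\begin{proof}
By the space hierarchy theorem, some language in EXPSPACE cannot be decided in
space $O(2^{\ell})$ on inputs of length $\ell$. Our reduction maps it to boards
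of side at most $\ell^{a}$, for some constant $a$. Take $\varepsilon<1/a$. The
last assertion follows from completeness.
\end{proof}

\section{Conclusions}
\label{sec:conclusions}

Go with superko is complete for exponential space. The exponentially long
history that makes it hard need not be supplied with the input, because the
players can be forced to create it themselves. Unless
EXPTIME${}={}$EXPSPACE, superko makes Go strictly harder than it is under the
rules of~\cite{Rob83}.

Only three cells in the construction are not kos. Some such cell is needed in a
simulation of this kind. With kos alone, $\Gamma$ would be undirected and its
winner could be found in exponential time~\cite{FSU93}. We do not know whether
two such cells suffice. It would also be interesting to know whether the
problem remains EXPSPACE-hard on boards of constant height, where our planar
tests no longer fit.

\end{document}
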